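\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Isoparametric hypersurfaces: reduction to rank one]{Isoparametric hypersurfaces in symmetric spaces\\ of non-compact type: reduction to rank one}
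\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an isoparametric hypersurface of a symmetric space of non-compact type is locally a homogeneous hypersurface, one of the tubes found by Dom\'inguez-V\'azquez and Sanmart\'in-L\'opez, or a canonical extension from a boundary component of rank one. This gives a complete classification unless some boundary component is a quaternionic or octonionic hyperbolic space. Outside that case, non-austere focal sets exist precisely in rank at least three, and there are infinitely many of them precisely in rank at least four. If the root system is reduced, inhomogeneous examples exist precisely in rank at least three.
\end{abstract}

\subjclass[2020]{53C40, 53C35, 53C42}
\keywords{Isoparametric hypersurface, homogeneous hypersurface, austere submanifold, symmetric space, non-compact type, canonical extension}
\maketitle

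\section{Introduction}

A hypersurface of a Riemannian manifold is isoparametric if, locally, it and its nearby parallel hypersurfaces have constant mean curvature. When a complete one and its parallels fill the ambient space, apart from focal submanifolds of codimension at least two, one speaks of an isoparametric family. The simplest examples are the homogeneous hypersurfaces, that is, the codimension one orbits of closed connected groups of isometries. Their focal submanifolds are austere: the spectrum of each shape operator is symmetric about zero.

Dom\'inguez-V\'azquez and Sanmart\'in-L\'opez~\cite[Theorem~A]{DS} showed that every symmetric space of non-compact type and rank $\geq 3$ carries an inhomogeneous isoparametric family with non-austere focal set, and uncountably many if the rank is $\geq 4$. In this article we obtain a classification theorem which yields the following converse.

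\begin{theo}\label{th:sharp}
Let $M$ be a symmetric space of non-compact type, none of whose irreducible factors is $\mathbb{O}H^2$ or $Sp_{p,q}/Sp_pSp_q$ with $1\leq p<q$. Then:
\begin{enumerate}[\rm(i)]
\item Every isoparametric family on $M$ with non-austere focal set is one of those constructed in~\cite{DS}. Up to congruence, there is no such family if $\rank M\leq 2$, exactly one if $\rank M=3$, and there are uncountably many if $\rank M\geq 4$.
\item $M$ admits an inhomogeneous isoparametric family if and only if $\rank M\geq 3$ or $M$ has one of the factors
\[
\C H^m\ (m\geq 3),\quad SU_{2,q}/S(U_2U_q)\ (q\geq 4),\quad SO_5(\mathbb{H})/U_5,\quad E_6^{-14}/Spin_{10}U_1.
\]
Otherwise, every connected isoparametric hypersurface of $M$ is an open part of a homogeneous hypersurface.
\end{enumerate}
\end{theo}

The existence statements here are due to~\cite{DS,DD,DV}; what is new is that there are no other examples. Three comments are in order.

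First, both rank bounds in~\cite{DS} are optimal, also among irreducible spaces. For instance, all isoparametric hypersurfaces of $SL_3(\R)/SO_3$, $E_6^{-26}/F_4$, $SO^0_{2,q}/SO_2SO_q$ and $G_2^2/SO_4$ are open parts of homogeneous ones.

Second, among spaces of non-compact type, isoparametric hypersurfaces had been classified in $\R H^m$ by Cartan~\cite{Cartan}, in $\C H^m$ by D\'iaz-Ramos, Dom\'inguez-V\'azquez and Sanmart\'in-L\'opez~\cite{DDS}, in $\R H^2\times\R H^2$ by Gao, Ma and Yao~\cite{GMY}, and recently in $\R H^m\times\R H^n$ by Li, Tan and Yao~\cite{LTY}, who build on work of de Lima and Pipoli~\cite{dLP}. We know of no earlier classification in an irreducible space of non-compact type and higher rank, or in any such space of rank $\geq3$, irreducible or not.

Third, as in those works, our classification is local: completeness is not assumed.

\medskip
We now state it. Write $M\cong G/K$, with $G$ the identity component of the isometry group and $K$ the stabilizer of a point $o$. Let $\g{g}=\g{k}\oplus\g{p}$ be the Cartan decomposition and $\g{g}=\g{k}\oplus\g{a}\oplus\g{n}$ an Iwasawa decomposition, with positive restricted roots $\cR^+$, root spaces $\g{g}_\lambda$, and groups $A$, $N$. Let $H_\delta\in\g{a}$ be the vector dual to $\frac12\sum_{\lambda\in\cR^+}(\dim\g{g}_\lambda)\lambda$. For a subspace $\g{b}\subset\g{a}$ and a simple root $\alpha$, let $S_\g{b}$ and $S_\alpha$ be the connected subgroups of $AN$ with Lie algebras
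\[
\g{b}\oplus\g{n}\qquad\text{and}\qquad \ker\alpha\oplus\g{n}_\alpha,\quad\text{where }\ \g{n}_\alpha=\bigoplus_{\lambda\in\cR^+\setminus\{\alpha,2\alpha\}}\g{g}_\lambda.
\]
The orbit $S_\g{b}\cdot o$ is minimal if and only if $H_\delta\in\g{b}$, and then the tubes around it are isoparametric~\cite[\S\S2.1--2.2]{DS}. The group $S_\alpha$ acts freely and polarly with minimal orbits. Each orbit meets exactly once the boundary component $B_\alpha$, the totally geodesic rank one subspace through $o$ determined by $\alpha$. Hence a hypersurface $\Sigma_0$ of $B_\alpha$ is isoparametric if and only if its \emph{canonical extension} $S_\alpha\cdot\Sigma_0$ is; see~\cite[Theorems~2.1 and~3.1]{DV} and~\cite{BT}.

\begin{theo}\label{th:classification}
Let $M$ be any symmetric space of non-compact type. A connected hypersurface $\Sigma$ of $M$ is isoparametric if and only if, up to congruence, one of the following holds:
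\begin{enumerate}[\rm(i)]
\item $\Sigma$ is an open part of a homogeneous hypersurface.
\item $\Sigma$ is an open part of a tube around $S_\g{b}\cdot o$, where $\g{b}\subset\g{a}$ has codimension at least two and contains $H_\delta$.
\item For some simple root $\alpha$, $\Sigma$ coincides near each of its points with the canonical extension of an isoparametric hypersurface of $B_\alpha$.
\end{enumerate}
\end{theo}

The classification of homogeneous hypersurfaces was completed by Sanmart\'in-L\'opez and Solonenko~\cite{SS}. For the spaces in Theorem~\ref{th:sharp}, each $B_\alpha$ is a real or complex hyperbolic space, so Theorem~\ref{th:classification} gives an explicit list (see \S\ref{subsec:sharp}). Theorem~\ref{th:classification} says nothing in rank one, and we do not classify the isoparametric hypersurfaces of $\mathbb{H}H^m$ and $\mathbb{O}H^2$. These are now the only missing cases. In particular, Theorem~\ref{th:sharp}~(i) holds for every $M$ if and only if all focal submanifolds of isoparametric families in those spaces are austere.

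An ingredient of the proof is the following Liouville type theorem, valid in every rank.

\begin{theo}\label{th:liouville}
Let $u$ be a smooth function on a connected open neighbourhood of $o$ in $M$ with $|\nabla u|=1$ and constant Laplacian. Then there are an Iwasawa decomposition $\g{g}=\g{k}\oplus\g{a}\oplus\g{n}$ and a unit vector $\zeta\in\g{a}$ such that $u(n\Exp(H)\cdot o)=u(o)+\langle\zeta,H\rangle$, for $n\in N$ and $H\in\g{a}$, wherever $u$ is defined.
\end{theo}

The proof of Theorem~\ref{th:classification} is case-free. The mean curvature of the parallel hypersurfaces has limits at $\pm\infty$. If they agree, we arrive at (i) or (ii). If they differ, the unit normal, regarded as a map into $\g{g}$, takes values in one adjoint orbit. The Taylor coefficients of its image stay bounded under certain diagonalizable one-parameter groups, so they must be invariant. This produces enough Killing fields tangent to $\Sigma$ to give (i) or (iii).

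Some of these ideas have precedents. Proposition~\ref{prop:type} is a counterpart of the constant angle theorems in~\cite{GMY,dLP}. The comparison of the normal flow with flows tangent to $\Sigma$ is used in~\cite{LTY} for $\R H^m\times\R H^n$. Lemma~\ref{lemma:bounds} iterates the Laplacian in the spirit of M\"unzner~\cite{Munzner}. The principle that a bounded tensor of non-zero weight vanishes is familiar from the rigidity theory of Anosov flows; see for example~\cite{BFL}.

\section{Proof of the main theorems}

We refer to~\cite[Chapter~2]{Eberlein} for background. For $x\in M$, let $\g{g}=\g{k}_x\oplus\g{p}_x$ be the Cartan decomposition at $x$, and identify $T_xM$ with $\g{p}_x$. The metric extends to an $\Ad(G)$-invariant symmetric bilinear form $\langle\cdot,\cdot\rangle$ on $\g{g}$, which is negative definite on each $\g{k}_x$. The Killing field $X^*$ of $X\in\g{g}$ has the $\g{p}_x$-component of $X$ as its value at $x$. We call $X$ \emph{hyperbolic} if $\ad X$ is diagonalizable over $\R$. We write $\ominus$ for orthogonal complement and $\Delta$ for the Laplacian, and we move the base point $o$ when convenient.

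Recall that, for $\zeta\in\g{p}$ with centralizer $\g{l}$ in $\g{g}$,
\begin{equation}\label{eq:standard}
\Ad(G)\zeta\cap\g{p}=\Ad(K)\zeta,\qquad \{x\in M:\zeta\in\g{p}_x\}=\Exp(\g{l}\cap\g{p})\cdot o.
\end{equation}
We also use that a solvable subalgebra spanned by hyperbolic elements lies in $\g{a}\oplus\g{n}$, for some Iwasawa decomposition with the given $\g{k}$. Indeed, it is triangular over $\R$ by Lie's theorem, and all maximal triangular subalgebras are conjugate to $\g{a}\oplus\g{n}$~\cite{Mostow}.

\subsection{Parallel hypersurfaces and a priori bounds}\label{subsec:bounds}
By a \emph{solution} we mean a smooth function $u$ on a connected open subset of $M$, or a germ of one, such that
\[
|\nabla u|=1,\qquad \Delta u=h(u)
\]
for some function $h$. Isoparametric hypersurfaces are, locally, the level sets of solutions.

Fix a point $x$ and put $\zeta=\nabla u(x)$. Let $\cA$ be the Hessian of $u$ at $x$, and $\cT$ the non-negative square root of $\ad(\zeta)^2|_{\g{p}_x}$. Thus $\ker\cT$ is the centralizer of $\zeta$ in $\g{p}_x$, and $\im\cT=[\g{k}_x,\zeta]$. Let $\phi_t(y)=\exp_y(t\nabla u)$. By the Jacobi equation, the differential of $\phi_t$ at $x$ is, up to parallel transport,
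\[
Y(t)=\cosh(t\cT)+\frac{\sinh(t\cT)}{\cT}\,\cA .
\]
For small $t$ we have $(\log\det Y)'(t)=h(u(x)+t)$. Therefore $h=D'/D$, where $D(t)=\sum_jp_j(t)e^{c_jt}$ with distinct real $c_j$ and non-zero real polynomials $p_j$, and
\begin{equation}\label{eq:D}
\det Y(t)=D(u(x)+t)/D(u(x))\qquad\text{for all }x\text{ and all }t\in\R.
\end{equation}
In particular $h$ is analytic, and so is $u$ by elliptic regularity. The function $D$ has finitely many real zeros. Put $h_+=\max c_j$ and $h_-=\min c_j$. As $t\to\pm\infty$, $h(t)$ tends to $h_\pm$ and all derivatives of $h$ tend to zero.

If $D(u(x)+t)\neq0$, then $\phi_t$ is a local diffeomorphism at $x$. By the Gauss lemma and~\eqref{eq:D}, $u_t:=u\circ\phi_t^{-1}+t$ is then a germ of solution at $\phi_t(x)$ with the same $h$. Its Hessian at that point is $\cA(t)=Y'(t)Y(t)^{-1}$, up to parallel transport.

\begin{lemma}\label{lemma:bounds}
For each $k\geq1$, $|\nabla^ku|(x)$ is bounded by a constant depending only on $M$, on $k$, and on bounds for finitely many of the numbers $h^{(j)}(u(x))$, $j\geq0$.
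\end{lemma}

\begin{proof}
Say that an expression has order $k$ if it is a universal polynomial in $\nabla u,\dots,\nabla^ku$ and the functions $h^{(j)}(u)$, with contractions by the metric and the curvature tensor $R$. Since $\nabla R=0$, the Ricci identity gives $\Delta\nabla^ku=\nabla^k(h(u))+R*\nabla^ku$, which has order $k$. Hence the Laplacian of an expression of order $k$ has order $k+1$. Now $|\nabla u|^2=1$ has order $0$, and
\[
2|\nabla^{k+2}u|^2=\Delta|\nabla^{k+1}u|^2-2\langle\nabla^{k+1}u,\Delta\nabla^{k+1}u\rangle .
\]
By induction, $|\nabla^{k+1}u|^2$ equals an expression of order $k$ for every $k$. The bounds follow by a second induction.
\end{proof}

Applied to $u_t$, the lemma shows that $\cA(t)$ is bounded for large $|t|$. Its entries are quotients of exponential polynomials with real exponents, so it has limits $\cA_\pm$ as $t\to\pm\infty$. The Riccati equation $\cA'+\cA^2=\cT^2$ gives
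\begin{equation}\label{eq:limits}
\cA_\pm^2=\cT^2,\qquad \tr\cA_\pm=h_\pm.
\end{equation}

\begin{lemma}\label{lemma:equal}
If $h_+=h_-$, then $\cA$ commutes with $\cT$, and $\cA^2=\cT^2$ on $\im\cT$.
\end{lemma}

\begin{proof}
Define $\Phi(V,V')=(V',\cT^2V)$ on $\g{p}_x\oplus\g{p}_x$. Then $e^{t\Phi}(V,\cA V)=(Y(t)V,\cA(t)Y(t)V)$. Let $w$ span the top exterior power of the graph of $\cA$. For large $|t|$ the norm of $e^{t\Phi}w$ is comparable to $|\det Y(t)|$, which is $e^{h_+t}$ times the modulus of a polynomial. Since $\Phi$ has real spectrum, $w$ is a generalized eigenvector of the induced derivation. So the graph of $\cA$ is invariant under the semisimple part of $\Phi$, and is the sum of its intersections with the generalized eigenspaces of $\Phi$. These are $\ker\cT\oplus\ker\cT$ and the spaces $\{(V,\pm\lambda V):\cT V=\lambda V\}$, $\lambda>0$. The lemma follows.
\end{proof}

\subsection{The type of the normal vector}\label{subsec:type}
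We regard the gradient of a solution as a map into the Lie algebra, $\mu(y)=\nabla u(y)\in\g{p}_y\subset\g{g}$. For $X\in\g{g}$ we have $X^*u=\langle X,\mu\rangle$. If this function is constant, then $\mu$ is equivariant under the flow of $X$, so $d\mu(X^*)=[X,\mu]$. Since transvections realize parallel transport, the maps associated with $u$ and $u_t$ correspond to each other under $\phi_t$, and
\begin{equation}\label{eq:dmu}
d\mu_x(V)=[V,\zeta]+\cA V,\qquad V\in\g{p}_x.
\end{equation}
We say that $u$ has \emph{constant type} if $\mu$ takes values in a single adjoint orbit. This means that all $K$-invariant polynomials on $\g{p}$, viewed as functions on $TM$, are constant on $\nabla u$. Equivalently, $\im\cA\subset\im\cT$ at every point, that is, $\cA$ vanishes on $\ker\cT$. By analyticity it suffices to check this on an open set.

\begin{proposition}\label{prop:type}
If $h_+>h_-$, then $u$ has constant type.
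\end{proposition}

\begin{proof}
Let $\tau(y)$ be the point of the closed positive Weyl chamber of $\g{a}$ that is conjugate to $\mu(y)$. Near a point where the face containing $\tau(y)$ has maximal dimension, $\tau$ stays in one open face. Hence, on some connected open set $U$, $\tau$ is analytic and there is an analytic map $g\colon U\to G$ with $g(y)\cdot o=y$ and $\mu=\Ad(g)\tau$. We use $g(y)$ to identify $T_yM$ with $\g{p}$.

Let $\g{a}_0$ be the span of $\tau(U)$. For a non-zero restriction $\beta$ of a positive root to $\g{a}_0$, let $\g{p}_\beta$ be the projection to $\g{p}$ of the sum of the positive root spaces with that restriction. Let $\Gamma$ be the finite set of linear forms $\sum_\beta k_\beta\beta$ with integers $|k_\beta|\leq\dim M$. By analyticity, we can shrink $U$ so that distinct elements of $\Gamma$ take distinct values at $\tau(y)$ for all $y\in U$. Then the $\g{p}_\beta$ are the eigenspaces of $\cT$ with non-zero eigenvalues $\beta(\tau)$. By~\eqref{eq:limits}, $\cA_\pm$ preserves $\g{p}_\beta$ and has trace $k^\pm_\beta\beta(\tau)$ on it, for an integer $k_\beta^\pm$. The forms $\omega_\pm=\sum k_\beta^\pm\beta\in\Gamma$ satisfy $\omega_\pm(\tau(y))=h_\pm$. This condition determines them, so they do not depend on $y$ in the connected set $U$.

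Let $\eta\in\g{a}_0$ be dual to $\omega_+-\omega_-$, and put $c=h_+-h_->0$. Then $\langle\eta,\tau\rangle=c$ on $U$. Consider the vector field $W=g_*\eta$. If $Z$ is the $\g{k}$-component of $g^{-1}dg(V)$, then
\[
\cA V=d\tau(V)+[Z,\tau],\qquad \nabla_VW=[Z,\eta]=\Theta\cA V,
\]
where $\Theta$ is $\beta(\eta)/\beta(\tau)$ on $\g{p}_\beta$ and zero on $\ker\cT$. The first formula gives $\langle\cA V,\eta\rangle=0$, so $\cA W=0$. As $\cA\nabla u=0$, the fields $W$ and $\nabla u$ commute. Therefore
\[
(\nabla u)(\dv W)=W(\dv\nabla u)=c\,h'(u).
\]
Along a gradient line $\tau$ is constant and $\Theta$ is parallel. So $\tr(\Theta\cA(t))-c\tr\cA(t)$ is constant for small $t$, and hence, being meromorphic, for all $t$. Letting $t\to\pm\infty$ gives $\omega_+(\eta)-ch_+=\omega_-(\eta)-ch_-$, that is, $|\eta|=c$. Since $|\tau|=1$ and $\langle\eta,\tau\rangle=c$, we get $\tau=\eta/c$ on $U$.
\end{proof}

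\subsection{A rigidity lemma}\label{subsec:rigidity}
Let $u$ be a solution of constant type near $o$. Put $\zeta=\mu(o)$ and $\cO=\Ad(G)\zeta$. Let $\g{l}$ be the centralizer of $\zeta$, $\g{m}=\im\cT=\g{p}\ominus(\g{l}\cap\g{p})$ and $d=\dim\g{m}$. Then $T_\zeta\cO=[\g{m},\zeta]\oplus\g{m}$ has dimension $2d$. By~\eqref{eq:dmu}, $\mu$ has constant rank $d$. Its image defines a germ $\cL$ of analytic submanifold of $\cO$ at $\zeta$, which we call the \emph{image germ} of $u$. It is parametrized by $\mu$ on $\Exp(\g{m})\cdot o$, and its tangent space is
\begin{equation}\label{eq:t}
\g{t}=\{[V,\zeta]+\cA V:V\in\g{m}\}.
\end{equation}

A germ at $\zeta$ of a $d$-dimensional analytic submanifold of $\cO$ is called \emph{transversal} if its tangent space meets $\g{m}$ trivially, that is, has the form~\eqref{eq:t} for some endomorphism of $\g{m}$. By~\eqref{eq:standard}, $\cO\cap\g{p}_y$ is a $d$-dimensional submanifold depending analytically on $y$, and for $y=o$ it is tangent to $\g{m}$ at $\zeta$. So a transversal germ meets it in a unique point near $\zeta$, and thereby defines an analytic unit vector field near $o$. The Taylor coefficients of this field at $o$ depend analytically on those of the germ. For $\cL$, the field is $\nabla u$.

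Let $\g{l}_0=\{X\in\g{l}:\langle X,\zeta\rangle=0\}$, and let $L_0$ be the corresponding connected subgroup of $G$.

\begin{lemma}\label{lemma:continuation}
\begin{enumerate}[\rm(a)]
\item If $D(u(o)+t)\neq0$, then $\Ad(\Exp(-t\zeta))\cL$ is the image germ of the solution $u_t\circ\Exp(t\zeta)$.
\item For every $l\in L_0$, $\Ad(l^{-1})\cL$ is the image germ of a solution $u^l$ with the same function $h$ and with $u^l(o)=u(o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. For (b), note that $\mu^{-1}(\zeta)$ is a submanifold of dimension $\dim(\g{l}\cap\g{p})$. By~\eqref{eq:standard} it coincides near $o$ with $\Exp(\g{l}\cap\g{p})\cdot o$. On this set $X^*u=\langle X,\zeta\rangle=0$ for $X\in\g{l}_0$. Hence, for $l$ near the identity, $u^l=u\circ l$ has the required properties.

Let $\Omega$ be the component of the identity in the open set of those $l\in L_0$ for which $\Ad(l^{-1})\cL$ is transversal. For $l\in\Omega$ this germ defines a vector field. The requirement that it be the gradient of a function $u^l$ with $u^l(o)=u(o)$ and $\Delta u^l=h(u^l)$ is a collection of equations on its Taylor coefficients. These equations are analytic in $l$, so they hold throughout $\Omega$. By Lemma~\ref{lemma:bounds}, the Hessians of the $u^l$ at $o$ are uniformly bounded. In view of~\eqref{eq:t}, $\Omega$ is closed, and so $\Omega=L_0$.
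\end{proof}

\begin{lemma}\label{lemma:rigidity}
Let $H\in\g{l}$ be hyperbolic and $\cL_s=\Ad(\Exp(-sH))\cL$. Suppose that, for all $s$ in an interval $I$, $\cL_s$ is the image germ of a solution, and that for each $k\geq1$ the $k$-th covariant derivatives of these solutions at $o$ are bounded on $I$.
\begin{enumerate}[\rm(a)]
\item If $I=[s_0,\infty)$, then $\cL_s$ converges as $s\to\infty$, with all Taylor coefficients, to a transversal analytic germ.
\item If $I=\R$ and $[H,\g{t}]\subset\g{t}$, then $H^*u$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H$ is hyperbolic, the tangent spaces of $\cL_s$ converge as $s\to\infty$ to an $\ad H$-invariant subspace $\g{t}_\infty$. It meets $\g{m}$ trivially because the Hessians are bounded. Choose an $\ad H$-invariant complement $\g{t}'$ of $\g{t}_\infty$ in $\g{g}$. For large $s$, $\cL_s-\zeta$ is the graph of an analytic germ $f_s\colon\g{t}_\infty\to\g{t}'$. By hypothesis and the inverse function theorem, each Taylor coefficient of $f_s$ is bounded as $s\to\infty$. In linear coordinates diagonalizing $\ad H$, such a coefficient has the form $ae^{bs}$. Thus $a=0$ whenever $b>0$, and the power series $f_s$ converge uniformly on a fixed polydisc. This proves (a).

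In case (b) we have $\g{t}_\infty=\g{t}$, and the same argument applies for all $s\in\R$. Hence $a=0$ unless $b=0$, so $\cL_s=\cL$. It follows that $[H,\mu(x)]\in\im d\mu_x$ for all $x$ near $o$. Fix such an $x$, write $\xi=\mu(x)$, and decompose $H=H_1+H_2\in\g{k}_x\oplus\g{p}_x$. By~\eqref{eq:dmu} there is $V_0\in\g{p}_x$ with $[H_2,\xi]=[V_0,\xi]$ and $[H_1,\xi]=\cA V_0$. As $\cA$ vanishes on $\ker\cT$, we obtain $[H_1,\xi]=\cA H_2$. Therefore
\[
\langle H,d\mu_x(V)\rangle=\langle H_1,[V,\xi]\rangle+\langle H_2,\cA V\rangle=\langle\cA H_2-[H_1,\xi],V\rangle=0
\]
for all $V\in\g{p}_x$. So $H^*u=\langle H,\mu\rangle$ is constant near $o$, and hence everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{th:liouville}}\label{subsec:liouville}
Here $h$ is constant, so $h_+=h_-$ and $D$ has no zeros. By Lemma~\ref{lemma:equal}, $\cA$ preserves $\ker\cT$, where $Y(t)=1+t\cA$. Thus $\cA$ vanishes on $\ker\cT$. Consequently $u$ has constant type and $\cA^2=\cT^2$ at every point. By~\eqref{eq:dmu},
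\[
[\zeta,d\mu(V)]=-\cT^2V+[\zeta,\cA V]=-d\mu(\cA V),
\]
so $[\zeta,\g{t}]\subset\g{t}$. By Lemmas~\ref{lemma:bounds} and~\ref{lemma:continuation}~(a), Lemma~\ref{lemma:rigidity}~(b) applies to $H=\zeta$. Since the base point is arbitrary,
\begin{equation}\label{eq:one}
\langle\mu(x),\mu(y)\rangle=1\qquad\text{for all }x,y.
\end{equation}

Let $\g{r}$ be the span of the image of $\mu$. For $X\in\g{r}$ the function $X^*u$ is constant by~\eqref{eq:one}, so $[X,\mu]=d\mu(X^*)$ takes values in $\g{r}$. Thus $\g{r}$ is a subalgebra. Moreover $[X,X']^*u=0$ for $X,X'\in\g{r}$, that is, $\langle[\g{r},\g{r}],\g{r}\rangle=0$. A non-zero semisimple subalgebra of $\g{g}$ meets some $\g{k}_x$ non-trivially, so it cannot be totally isotropic. By the Levi decomposition, $\g{r}$ is solvable. It is spanned by hyperbolic elements, so $\g{r}\subset\g{a}\oplus\g{n}$ for some Iwasawa decomposition. Then $\zeta=\mu(o)\in\g{p}\cap(\g{a}\oplus\g{n})=\g{a}$. As $\g{n}$ is orthogonal to $\g{a}\oplus\g{n}$, equation~\eqref{eq:one} says that the $\g{a}$-component of $\mu(y)$ is a unit vector whose inner product with $\zeta$ is $1$. Hence $\mu(y)\in\zeta+\g{n}$. This means that $X^*u=0$ for $X\in\g{n}$ and $H^*u=\langle\zeta,H\rangle$ for $H\in\g{a}$, which proves Theorem~\ref{th:liouville}.

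We note for later use that $\mu(g\cdot o)=\Ad(g)\zeta$ for $g\in AN$. In particular,
\begin{equation}\label{eq:horo}
\g{t}=[\zeta,\g{n}],\qquad \im\mu\subset\zeta+(\text{the subalgebra generated by }\g{t}).
\end{equation}
The inclusion holds because that subalgebra is an ideal of $\g{a}\oplus\g{n}$ containing $[\g{a}\oplus\g{n},\zeta]$.

\subsection{Proof of Theorem~\ref{th:classification} when $h_+=h_-$}\label{subsec:tubes}
As recalled in the introduction, all hypersurfaces listed in Theorem~\ref{th:classification} are isoparametric. Conversely, let $\Sigma$ be connected and isoparametric. Since $\Sigma$ is analytic, it suffices to establish (i) or (ii) near one point. So let $\Sigma=\{u=r\}$ for a solution $u$, and assume in this subsection that $h_+=h_-$.

By Lemma~\ref{lemma:equal}, $\det Y(t)=e^{h_+t}\prod_i(1+\kappa_it)$, where the $\kappa_i$ are the eigenvalues of $\cA$ on $\ker\cT$. If $D$ has no real zero, then $h$ is constant. By Theorem~\ref{th:liouville}, $\Sigma$ is then an open part of an orbit of $S_\g{b}$ with $\g{b}=\g{a}\ominus\R\zeta$, and (i) holds.

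Otherwise, add a constant to $u$ so that the largest real zero of $D$ is $0$, and let $k-1\geq1$ be its multiplicity. The map $\phi_{-r}|_\Sigma$ has a kernel of constant dimension $k-1$. After shrinking $\Sigma$, its image is a submanifold $F$ of codimension $k$. The velocities of the normal geodesics at $F$ form an open subset $\mathcal{V}$ of the unit normal bundle of $F$, and $\Sigma=\exp(r\mathcal{V})$. Let $\cS$ denote the shape operator of $F$.

Let $\xi\in\mathcal{V}$ be based at $p$. By Lemma~\ref{lemma:equal}, the $F$-Jacobi fields orthogonal to the geodesic $\exp(t\xi)$ have a basis consisting of fields $e^{\pm\lambda t}V$, with $\cT V=\lambda V\neq0$, and $(a+bt)V$, with $\cT V=0$. Here the $V$ are parallel and orthonormal. The fields vanishing at $t=0$ account for $\nu_pF\ominus\R\xi$. The others give a basis of $T_pF$ consisting of eigenvectors of $\cS_\xi$. Hence:
\begin{itemize}
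\item $\nu_pF\subset\ker\cT$, the operator $\cS_\xi$ commutes with $\cT$ on $T_pF$, and $\cS_\xi^2=\cT^2$ on $\im\cT$;
\item the non-zero eigenvalues of $\cS_\xi$ on $T_pF\cap\ker\cT$ are the numbers $1/t_j$, where the $t_j$ are the negative zeros of $D$, counted with multiplicity;
\item the trace of $\cS_\xi$ on $\im\cT$ is $-h_+$.
\end{itemize}
As $\mathcal{V}$ is open, $\nu_pF$ is an abelian subspace of $\g{p}_p$. Decompose $T_pF=\bigoplus_\beta E_\beta$, where $\beta$ runs through linear forms on $\nu_pF$ taken up to sign, and $\ad(\xi)^2=\beta(\xi)^2$ on $E_\beta$ for all $\xi\in\nu_pF$. For generic $\xi\in\mathcal{V}\cap\nu_pF$, the $E_\beta$ are the eigenspaces of $\cT$ on $T_pF$. So $\cS_\xi$ preserves each $E_\beta$, and $\cS_\xi^2=\beta(\xi)^2$ on $E_\beta$ if $\beta\neq0$. These conditions are homogeneous and polynomial in $\xi$, so they hold for all $\xi\in\nu_pF$.

A linear form that is constant on a non-empty open subset of the unit sphere of $\R^k$, $k\geq2$, is zero. Applying this to $\tr(\cS_\xi|_{E_0})=\sum1/t_j$, we see that $D$ has no negative zeros and that $\cS_\xi|_{E_0}=0$. Applying it to $\tr\cS_\xi$, we see that $F$ is minimal. Furthermore, $\cS_\xi|_{E_\beta}$ is linear in $\xi$ and vanishes when $\beta(\xi)=0$, so it is $\beta(\xi)$ times a fixed operator. Thus the shape operators commute. Since the normal spaces are abelian, the Ricci equation shows that the normal bundle of $F$ is flat.

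Take $o\in F$, and extend each $b\in\nu_oF$ to a local parallel normal field $\xi_b$. In the coordinates $(p,b)\mapsto\exp_p(\xi_b)$, the metric of $M$ is $\langle e^{-2\cS_{\xi_b}}\cdot,\cdot\rangle+|db|^2$, because $\cS_\xi^2=\ad(\xi)^2$ on $TF$. Since $F$ is minimal, the volume density does not depend on $b$. So, for $a\in\nu_oF$, the function $v_a(p,b)=\langle a,b\rangle$ is harmonic and $|\nabla v_a|=|a|$. Its gradient map $\mu_a$ is linear in $a$, and $\mu_a(o)=a$.

The differential of $\mu_a$ at $o$ vanishes on $\nu_oF$. On $E_\beta$ it is $V\mapsto[V,a]-\cS_aV$, which is $\beta(a)$ times a fixed map. Its image is therefore the same subspace $\g{t}$ for all generic $a$, by which we mean those $a$ with the same centralizer in $\g{p}$ as $\nu_oF$. Apply Theorem~\ref{th:liouville} to $v_a$ for one generic unit vector $a$. We get an Iwasawa decomposition with $a\in\g{a}$ and $\g{t}\subset\g{n}$. By genericity $\g{a}$ centralizes $\nu_oF$, so $\nu_oF\subset\g{a}$. For any other generic $a'$, the inclusion~\eqref{eq:horo} for $v_{a'}$ gives $\im\mu_{a'}\subset a'+\g{n}$ with this same $\g{n}$. By linearity this holds for all $a'\in\nu_oF$.

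Put $\g{b}=\g{a}\ominus\nu_oF$. Then the Killing fields of $\g{b}\oplus\g{n}$ annihilate every $v_{a'}$. Comparing dimensions, $F$ coincides with $S_\g{b}\cdot o$ near $o$. Since $F$ is minimal, $H_\delta\in\g{b}$, and (ii) holds.

\subsection{Proof of Theorem~\ref{th:classification} when $h_+>h_-$}\label{subsec:killing}
Take $o\in\Sigma$. By Proposition~\ref{prop:type}, $u$ has constant type, and we use the notation of \S\ref{subsec:rigidity}. Put $a_t=\Ad(\Exp(-t\zeta))$. We will show that the Lie algebra
\[
\g{s}=\{X\in\g{g}:X^*u=0\}
\]
is large. Note that $\g{s}$ is the orthogonal space of $\im\mu$, and that by analyticity it can be computed near any point.

\smallskip\noindent\emph{Step 1: the limit solution.}
By Lemmas~\ref{lemma:bounds}, \ref{lemma:continuation}~(a) and~\ref{lemma:rigidity}~(a), $a_t\cL$ converges as $t\to\infty$ to a transversal germ $\cL^+$. Passing to the limit in the Taylor coefficients, $\cL^+$ is the image germ of a solution $v$ with $\Delta v=h_+$. By Theorem~\ref{th:liouville} and~\eqref{eq:horo}, there is an Iwasawa decomposition with $\zeta\in\g{a}$ such that
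\begin{equation}\label{eq:limit}
\g{t}^+:=\lim_{t\to\infty}a_t\g{t}=[\zeta,\g{n}],\qquad \g{c}\oplus\g{n}\subset\g{e}:=\{X\in\g{g}:X^*v=0\},
\end{equation}
where $\g{c}=\g{a}\ominus\R\zeta$.

\smallskip\noindent\emph{Step 2: if $H\in\g{l}_0$ is hyperbolic and $[H,\g{t}^+]\subset\g{t}^+$, then $[H,\g{t}]\subset\g{t}$ and $H\in\g{s}$.}
Let $w$ span $\Lambda^d\g{t}$, fix a norm on $\Lambda^d\g{g}$, and put $w_l=\Ad(l^{-1})w$ for $l\in L_0$. By~\eqref{eq:dmu} and the compatibility of $\mu$ with $\phi_t$,
\[
a_t([V,\zeta]+\cA V)=[Y(t)V,\zeta]+\cA(t)Y(t)V,\qquad V\in\g{m}.
\]
Here $Y(t)$ preserves $\g{m}$ and is the identity on $\ker\cT$. The same formula holds for each solution $u^l$ of Lemma~\ref{lemma:continuation}~(b). All of these have the same $\det Y(t)$, by~\eqref{eq:D}. Their operators $\cA$ and $\cA(t)$ are bounded uniformly in $l$ and in large $t$, by Lemma~\ref{lemma:bounds}. Hence there are $C$ and $t_0$ such that
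\[
C^{-1}|\det Y(t)|\,\|w_l\|\leq\|a_tw_l\|\leq C|\det Y(t)|\,\|w_l\|\qquad\text{for all }l\in L_0,\ t\geq t_0.
\]
Take $l$ to be the identity. Since $\ad\zeta$ is diagonalizable, we find that $e^{-h_+t}\det Y(t)$ has a finite non-zero limit, and that $e^{-h_+t}a_tw$ converges to a non-zero vector $w^+$. This vector spans $\Lambda^d\g{t}^+$, and it is the component of $w$ in the $h_+$-eigenspace of $-\ad\zeta$. As $\Ad(l)$ commutes with $a_t$, letting $t\to\infty$ yields
\begin{equation}\label{eq:plucker}
\|\Ad(l^{-1})w\|\leq C'\|\Ad(l^{-1})w^+\|\qquad\text{for all }l\in L_0.
\end{equation}
Now $w^+$ is an eigenvector of $\ad H$, say with eigenvalue $b$. By~\eqref{eq:plucker}, $e^{-bs}\Ad(\Exp sH)w$ is bounded for $s\in\R$. Since $H$ is hyperbolic, $w$ is also an eigenvector, that is, $[H,\g{t}]\subset\g{t}$. By Lemmas~\ref{lemma:bounds} and~\ref{lemma:continuation}~(b), Lemma~\ref{lemma:rigidity}~(b) applies. So $H^*u$ is constant, equal to $\langle H,\zeta\rangle=0$.

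\smallskip\noindent\emph{Step 3: moving the base point.}
By Step 2, $\g{c}\subset\g{s}$ and $\g{t}$ is $\ad\g{c}$-invariant. For an $\ad\g{c}$-invariant subspace $\g{v}\subset\g{g}$ and $\beta\in\g{c}^*$, let $\g{v}^\beta$ be the corresponding weight space. Put $\g{q}=\{X\in\g{l}:[X,\g{t}^+]\subset\g{t}^+\}$. We claim that
\begin{equation}\label{eq:dimension}
\dim\g{s}^\beta\geq\dim\g{q}^\beta+\dim\g{t}^\beta\qquad\text{for all }\beta\neq0.
\end{equation}
For $X\in\g{q}$ and $H\in\g{c}$, Step 2 applies to $\Ad(\Exp sX)H$. Differentiating in $s$ gives $[\g{q},\g{c}]\subset\g{s}$, so $\g{q}^\beta\subset\g{s}^\beta$ for $\beta\neq0$.

Next, Steps 1 and 2 hold at every point $y$ near $o$, and give subspaces $\g{t}_y^+$. These depend smoothly on $y$, by the description of $w^+$ as an eigencomponent. Move the pair $(\mu(y),\g{t}^+_y)$ to $o$ by a transvection. By~\eqref{eq:limit} and the conjugacy of Iwasawa decompositions, the result is $K$-conjugate to $(\zeta',[\zeta',\g{n}])$ for some $\zeta'$ in the finite set $\cO\cap\g{a}$. Since $K$-orbits are compact, near $o$ it stays in a single $K$-orbit. Hence there is a smooth map $g$ from a neighbourhood of $o$ to $G$, with $g(o)$ the identity, such that
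\[
\Ad(g(y))\zeta=\mu(y),\qquad \Ad(g(y))\g{t}^+=\g{t}_y^+.
\]
Step 2 at the point $y$ gives $\Ad(g(y))\g{c}\subset\g{s}$. Differentiating at $o$, we see that $X_V=dg_o(V)$ satisfies $[X_V,\g{c}]\subset\g{s}$ and $[X_V,\zeta]=d\mu_o(V)$, for each $V\in\g{p}$. The components of $X_V$ of non-zero weight therefore lie in $\g{s}$, and $\g{t}^\beta\subset[\g{s}^\beta,\zeta]$ for $\beta\neq0$. Thus the image of $\ad\zeta$ on $\g{s}^\beta$ contains $\g{t}^\beta$, and its kernel contains $\g{q}^\beta$. This proves~\eqref{eq:dimension}.

\smallskip\noindent\emph{Step 4: comparison with the limit.}
The limit $\g{s}_+=\lim_{t\to\infty}a_t\g{s}$ is a subalgebra containing $\g{c}$. Since $a_t\g{s}$ is orthogonal to $a_t\cL$, we have $\g{s}_+\subset\g{e}$. The elements of $\g{e}$ preserve $v$, and hence $\cL^+$. So $[\g{e},\zeta]\subset\g{t}^+$ and $\g{e}\cap\g{l}\subset\g{q}$. As $a_t$ preserves the weight spaces of $\g{c}$, inequality~\eqref{eq:dimension} gives, for $\beta\neq0$,
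\[
\dim\g{e}^\beta\leq\dim\g{q}^\beta+\dim(\g{t}^+)^\beta=\dim\g{q}^\beta+\dim\g{t}^\beta\leq\dim\g{s}^\beta=\dim\g{s}_+^\beta.
\]
Therefore
\begin{equation}\label{eq:contains}
\g{s}_+^\beta=\g{e}^\beta\supset\g{n}^\beta\qquad\text{for all }\beta\neq0.
\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
Suppose first that no simple root vanishes on $\g{c}$. By~\eqref{eq:contains}, $\g{s}_+$ contains all simple root spaces. These generate $\g{n}$, so $\g{c}\oplus\g{n}\subset\g{s}_+$. Hence, for large $t$, the Killing fields of $\g{s}$ span a subspace of dimension at least $\dim M-1$ at $\Exp(t\zeta)\cdot o=\phi_t(o)$. They satisfy $X^*\circ\phi_t=d\phi_t(X^*)$, so they span $T_o\Sigma$. Thus, near $o$, the level sets of $u$ are open parts of orbits of the connected group $S$ with Lie algebra $\g{s}$. The closure $\bar S$ normalizes $S$. If $\bar S$ were transitive, all $S$-orbits would be congruent and $h$ would be constant, contradicting $h_+>h_-$. So $\bar S\cdot o$ is a homogeneous hypersurface, and (i) holds.

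Suppose now that a simple root $\alpha$ vanishes on $\g{c}$, so that $\g{c}=\ker\alpha$. A root that differs from an element of $\cR^+\setminus\{\alpha,2\alpha\}$ by a multiple of $\alpha$ again belongs to this set. Hence $\g{n}_\alpha$ is a sum of full weight spaces $\g{g}^\beta$ with $\beta\neq0$. For these weights, \eqref{eq:contains} gives $\dim\g{s}^\beta=\dim\g{g}^\beta$. So $\g{s}$ contains the Lie algebra $\ker\alpha\oplus\g{n}_\alpha$ of $S_\alpha$. By analyticity, its Killing fields are tangent to $\Sigma$ at every point. The projection $M\to B_\alpha$ along the $S_\alpha$-orbits is a Riemannian submersion with minimal fibres. Near each point of $\Sigma$, the signed distance to $\Sigma$ is therefore the pullback of a solution on $B_\alpha$, and (iii) holds. This completes the proof of Theorem~\ref{th:classification}.

\subsection{Proof of Theorem~\ref{th:sharp}}\label{subsec:sharp}
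The excluded factors are exactly the irreducible spaces with a simple root $\alpha$ such that $\dim\g{g}_{2\alpha}\in\{3,7\}$. So each $B_\alpha$ is homothetic to $\R H^m$ or $\C H^m$.

A connected isoparametric hypersurface of $\R H^m$ or $\C H^2$ is an open part of a homogeneous one~\cite{Cartan,DDS}. In $\C H^m$, $m\geq3$, the only other possibility is an open part of a tube around one of the austere submanifolds $W_\g{w}$ of~\cite{DD}; this is the main theorem of~\cite{DDS}. Here $\g{w}$ is a subspace of $\g{g}_\alpha$, and $W_\g{w}$ is the orbit through $o$ of the subgroup of the Iwasawa group of $\C H^m$ obtained by replacing $\g{g}_\alpha$ by $\g{w}$ in its Lie algebra.

Canonical extension preserves homogeneity and adds to the shape operator a diagonal block given by the shape operator of an $S_\alpha$-orbit~\cite[Theorem~2.1]{DV}. These orbits are austere: the isotropy group of $B_\alpha$ at a point normalizes $S_\alpha$ and is transitive on the unit normal vectors of the orbit there. So canonical extension preserves austerity in both directions.

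By Theorem~\ref{th:classification} and analyticity, every connected isoparametric hypersurface of $M$ is therefore congruent to an open part of one of the following:
\begin{enumerate}[(1)]
\item a homogeneous hypersurface;
\item a tube around $S_\g{b}\cdot o$, where $H_\delta\in\g{b}$ and $\g{b}$ has codimension at least two in $\g{a}$;
\item a tube around the austere submanifold $S_\alpha\cdot W_\g{w}$, where $B_\alpha\cong\C H^m$ and $m\geq3$.
\end{enumerate}
An isoparametric family is determined by any of its regular leaves, so the same list describes all families. Only those in (2) can have a non-austere focal set, and they require $\rank M\geq3$. If $\rank M=3$, then necessarily $\g{b}=\R H_\delta$. This gives a single congruence class, which is non-austere by~\cite[Theorem~B]{DS}. If $\rank M\geq4$, there are uncountably many non-austere classes by~\cite[Theorem~A]{DS}. This proves (i).

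If $\rank M\geq3$, inhomogeneous families exist by~\cite{DS}. If $\rank M\leq2$, case (3) occurs exactly when $M$ has one of the factors listed in Theorem~\ref{th:sharp}~(ii), and then it includes families with non-constant principal curvatures~\cite[\S4.1]{DV}. Otherwise only case (1) remains. This proves (ii).

\begin{thebibliography}{99}

\bibitem{BFL} Y.~Benoist, P.~Foulon, F.~Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables, \emph{J. Amer. Math. Soc.} \textbf{5} (1992), 33--74.

\bibitem{BT} J.~Berndt, H.~Tamaru, Cohomogeneity one actions on symmetric spaces of noncompact type, \emph{J. Reine Angew. Math.} \textbf{683} (2013), 129--159.

\bibitem{Cartan} \'E.~Cartan, Familles de surfaces isoparam\'etriques dans les espaces \`a courbure constante, \emph{Ann. Mat. Pura Appl.} \textbf{17} (1938), 177--191.

\bibitem{dLP} R.~F.~de Lima, G.~Pipoli, Isoparametric hypersurfaces in products of simply connected space forms, arXiv:2511.12527.

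\bibitem{DD} J.~C.~D\'iaz-Ramos, M.~Dom\'inguez-V\'azquez, Isoparametric hypersurfaces in Damek-Ricci spaces, \emph{Adv. Math.} \textbf{239} (2013), 1--17.

\bibitem{DDS} J.~C.~D\'iaz-Ramos, M.~Dom\'inguez-V\'azquez, V.~Sanmart\'in-L\'opez, Isoparametric hypersurfaces in complex hyperbolic spaces, \emph{Adv. Math.} \textbf{314} (2017), 756--805.

\bibitem{DV} M.~Dom\'inguez-V\'azquez, Canonical extension of submanifolds and foliations in noncompact symmetric spaces, \emph{Int. Math. Res. Not.} (2015), no.~22, 12114--12125.

\bibitem{DS} M.~Dom\'inguez-V\'azquez, V.~Sanmart\'in-L\'opez, Isoparametric hypersurfaces in symmetric spaces of non-compact type and higher rank, \emph{Compos. Math.} \textbf{160} (2024), 451--462; arXiv:2109.03850.

\bibitem{Eberlein} P.~B.~Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.

\bibitem{GMY} D.~Gao, H.~Ma, Z.~Yao, On hypersurfaces of $\mathbb{H}^2\times\mathbb{H}^2$, \emph{Sci. China Math.} \textbf{67} (2024), 339--366.

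\bibitem{LTY} H.~Li, R.~Tan, Z.~Yao, Complete classification of isoparametric hypersurfaces in $\mathbb{H}^m\times\mathbb{H}^n$, arXiv:2609.34876.

\bibitem{Mostow} G.~D.~Mostow, On maximal subgroups of real Lie groups, \emph{Ann. of Math.} \textbf{74} (1961), 503--517.

\bibitem{Munzner} H.~F.~M\"unzner, Isoparametrische Hyperfl\"achen in Sph\"aren, \emph{Math. Ann.} \textbf{251} (1980), 57--71.

\bibitem{SS} V.~Sanmart\'in-L\'opez, I.~Solonenko, Classification of cohomogeneity-one actions on symmetric spaces of noncompact type, arXiv:2501.05553.

\end{thebibliography}

\end{document}
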